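\documentclass[11pt]{article}
\usepackage[a4paper,margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\one}{\mathbf 1}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\nlr}{\nleftrightarrow}
\newcommand{\hL}{\widehat{\mathcal L}}
\newcommand{\cD}{\mathcal D}
\newcommand{\eps}{\varepsilon}
\title{Asymptotic expansion of the critical one-arm probability\\
for the metric-graph loop soup in dimension six}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let \(\theta_d(r)\) be the one-arm probability of the critical loop soup on the
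metric graph of \(\Z^d\). Gao~\cite{Gao26} proved that
\(\theta_6(r)\asymp r^{-2}(\log r)^{1/2}\). We prove that \(\theta_6(r)\) has an
asymptotic expansion to all orders in \(1/\log r\). It begins
\[
 \theta_6(r)=A_6r^{-2}\Bigl(\log r-\frac78\log\log r+B
   +\frac{49}{64}\frac{\log\log r}{\log r}+\cdots\Bigr)^{1/2},
\]
with an explicit amplitude \(A_6\). For \(d>6\) we obtain
\(\theta_d(r)=A_dr^{-2}(1+O(r^{-c}))\). The proof iterates the BFS--Dynkin
isomorphism to produce a renormalized diagram expansion with controlled
remainder. The coefficient \(7/8\) comes from its two-loop term.
\end{abstract}

\tableofcontents

\section{Introduction}

At the upper critical dimension of a lattice model, the renormalization group
predicts more than a power of a logarithm. The effective coupling at scale \(r\)
should decay like \(1/\log r\), and critical observables should have asymptotic
expansions in this coupling. One-loop terms determine the logarithmic exponents.
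Two-loop terms add a universal correction of relative order
\(\log\log r/\log r\); see~\cite{SJ03} for Bernoulli percolation.

We prove such an expansion for the clusters of the Brownian loop soup of
intensity \(\frac12\) on the metric graph \(\widetilde\Z^6\). By Lupu's
coupling~\cite{Lup16}, these are the sign clusters of the Gaussian free field (GFF).
Let \(\theta_d(r)\) be the probability that the cluster of the origin in
\(\widetilde\Z^d\) reaches \(\ell^\infty\)-distance \(r\). Following the
predictions of~\cite{Wer21}, its order was found for \(d\ne6\)
in~\cite{DW20,CD25,DPR24,CD24}. Gao~\cite[Theorem~1.1]{Gao26} gave a common
proof in all dimensions and settled the case \(d=6\):
\begin{equation}\label{eq:known}
 \theta_d(r)\asymp
 \begin{cases}
 r^{-(d-2)/2},&d=3,4,5,\\
 r^{-2}(\log r)^{1/2},&d=6,\\
 r^{-2},&d>6.
 \end{cases}
\end{equation}
The six-dimensional estimate was also announced by Rodriguez, Shi and
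Zhang~\cite{RSZ26}. For \(d=3,4,5\), Cai and Ding~\cite{CD26} have proved exact
asymptotics for the tail of the cluster diameter, with a power saving in the
error, and they remark that their proof adapts to \(\theta_d\).
This paper concerns \(d\ge6\).

\paragraph{Notation.}
Edges of \(\widetilde\Z^d\) have length \(d\), so that the Green function \(G\)
agrees on \(\Z^d\) with that of simple random walk. The \(n\)-step kernel of
this walk is \(p_n\), and \(|\cdot|\) is the \(\ell^\infty\)-norm. We write
\(I\lr J\) if some cluster meets both \(I\) and \(J\). The symbols
\(\lesssim\), \(\gtrsim\) and \(\asymp\) denote comparisons up to constants. We set
\[
 \kappa=\sqrt{2/(\pi G(0,0))}.
\]

\subsection{Main results}

Let \(U_d\) be the positive solution of
\[
 \Delta U_d=U_d^2\ \text{ in }(-1,1)^d,\qquad
 U_d(x)\to\infty\ \text{ as }|x|\to1 .
\]
It exists and satisfies \(U_d(x)\lesssim(1-|x|)^{-2}\) by~\cite{Kel57,Oss57}.
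It is unique by scaling and the maximum principle.

\begin{theorem}\label{thm:main}
Let \(d=6\) and \(A_6=\sqrt3\,U_6(0)/(\pi^2\sqrt{G(0,0)})\). There are a
constant \(B\) and polynomials \(P_1,P_2,\ldots\) such that, for every
\(N\ge0\), as \(r\to\infty\),
\[
 \theta_6(r)=\frac{A_6}{r^2}\Bigl(\log r-\frac78\log\log r+B
 +\sum_{k=1}^N\frac{P_k(\log\log r)}{(\log r)^k}
 +o\bigl((\log r)^{-N}\bigr)\Bigr)^{1/2}.
\]
The polynomial \(P_k\) has degree \(k\) and leading coefficient
\((7/8)^{k+1}/k\).
\end{theorem}

In particular, the relative error in the approximation
\(\theta_6(r)\sim A_6r^{-2}(\log r)^{1/2}\) is asymptotic to
\(-\frac7{16}\log\log r/\log r\). We do not compute \(B\), and we make no claim
that the series converges.

Above dimension six, the same argument gives a power saving. The amplitude
involves the vertex function \(b\) defined in~\eqref{eq:b}.

\begin{theorem}\label{thm:high}
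For every \(d>6\), the limit \(b(\infty)\) is positive, and there is \(c>0\)
such that
\[
 \theta_d(r)=A_dr^{-2}\bigl(1+O(r^{-c})\bigr),\qquad
 A_d=\frac{\kappa\,U_d(0)}{d\,b(\infty)}.
\]
\end{theorem}

We do not determine the best exponent \(c\). For scaling limits and
leading-order one-arm asymptotics in high-dimensional Bernoulli percolation,
see~\cite{BH26,CCFK26}.

\subsection{Proof strategy}

\noindent\textbf{The diagram expansion.}
If two paths are connected through the loop soup, we locate the first connected
pair of points and use the BFS--Dynkin isomorphism to insert a new path between
them. The new path must not be connected to the earlier parts of the old ones.
Near each of its endpoints, this condition has a weighted probability
\(b(\cdot)\), which is small in dimension six. We keep these local conditions and
expand all the others in the same way. Every step produces two more factors of
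\(b\), and every remainder can be bounded by dropping the nonlocal conditions.

The function \(b\) is a variant of Gao's weighted escape probability, and the use
of an inserted path to extract it is taken from~\cite{Gao26}. Decomposition at a
first intersection is classical for random walks~\cite{Law91}, and the iteration
is in the spirit of the lace expansion~\cite{HS90}.
Hutchcroft~\cite{Hut25} used the flow of a vertex factor to find leading
logarithmic corrections in long-range percolation.

\medskip\noindent\textbf{The flow of the vertex function.}
Applied to \(b\) itself, the expansion shows that
\(g(n)=27\pi^{-3}b(n)^2\) follows a discrete version of
\begin{equation}\label{eq:beta}
 \frac{dg}{d\log n}=-g^2+\frac74g^3+\cdots,\qquad n=r^2 .
\end{equation}
The ratio \(7/4\) agrees with the two-loop beta function of cubic field
theory~\cite[(3.1)]{Gra15} at the values \(T_2=0\), \(T_5=2T_3^2\) of the
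two-state Potts model. That theory was proposed for FK--Ising clusters
in~\cite{WJ24}. The agreement plays no role in the proof.

\medskip\noindent\textbf{The one-arm probability.}
We replace the boundary of the box by Poisson marks just outside it, a ghost
field as in~\cite{AB87}, and remove marked clusters one at a time. To leading
order, the removed set acts on a random walk like a potential solving a
semilinear equation. We compare the two evolutions through their generators and
iterate, as in weak error expansions for diffusions~\cite{TT90}. This shows that
\(b(r^2)r^2\theta_6(r)\) has an asymptotic power series in \(g(r^2)\).

\medskip\noindent\textbf{Organization.}
Section~\ref{sec:prelim} states the inputs and defines \(b\).
Section~\ref{sec:expansion} develops the diagram expansion, and
Section~\ref{sec:flow} derives~\eqref{eq:beta}. Theorems~\ref{thm:main}
and~\ref{thm:high} are proved in Sections~\ref{sec:arm} and~\ref{sec:high}.

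\section{Preliminaries}\label{sec:prelim}

In this section \(d\ge6\).

\subsection{Loop soup and Gaussian free field}

For an open set \(D\subset\widetilde\Z^d\), let \(\P_D\) be the law of the loops
contained in \(D\), let \(\hL\) be their occupation field, and let \(G_D\) be the
Green function of \(D\). We use the following facts from~\cite{Lup16}. The field
\(|\phi|=(2\hL)^{1/2}\) is the modulus of a GFF with covariance \(G_D\). The
clusters are the components of \(\{\hL>0\}\), and they are bounded. Moreover,
\begin{equation}\label{eq:two}
 \P_D(x\lr y)=\frac2\pi\arcsin\frac{G_D(x,y)}{\sqrt{G_D(x,x)G_D(y,y)}}
 \le\P(x\lr y)\lesssim G(x,y).
\end{equation}
Finally, the Markov property holds: given the clusters of finitely many
vertices, the occupation field on the complement \(D'\) of their closures has
law \(\P_{D'}\).

Let \(\mu^{z,z'}\) be the Brownian path measure from \(z\) to \(z'\), of total
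mass \(G(z,z')\). We identify a path \(\gamma\) with its trace when convenient and
write \(\ell(\gamma)\) for its local times. For a function \(v\) on \(\Z^d\), put
\(v(\gamma)=\sum_xv(x)\ell_x(\gamma)\) and \(\mu^{x,v}=\sum_yv(y)\mu^{x,y}\). Set
\[
 \omega_z^\gamma=\bigl(2\hL_z+2\ell_z(\gamma)\bigr)^{-1/2}.
\]
The BFS--Dynkin isomorphism~\cite{BFS82,Dyn84}, in the form used
in~\cite[Section~4.1]{Gao26}, states that for measurable \(F\ge0\),
\begin{equation}\label{eq:insert}
 \E_D[F(\hL);z\lr z']=\int\mu^{z,z'}(d\gamma)\,\one_{\gamma\subset D}\,
 \E_D\bigl[\omega_z^\gamma\omega_{z'}^\gamma F(\hL+\ell(\gamma))\bigr].
\end{equation}
Adding \(\ell(\gamma)\) merges the clusters that meet \(\gamma\). It therefore has
the effect
\begin{equation}\label{eq:update}
 \one_{I\lr J}\ \longmapsto\
 \one_{I\lr J}\vee\bigl(\one_{I\lr\gamma}\one_{J\lr\gamma}\bigr).
\end{equation}

From~\cite{Gao26} we use the upper bounds in~\eqref{eq:known} and one more
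estimate. Let \(d=6\), take the loop soup in the box of radius \(R\), and add an
independent Brownian motion \(Z\) from \(0\), stopped on leaving the box. Let
\(\mathcal K_R\) be the vertex set of the resulting cluster of \(0\). Let
\(e_{\mathcal K_R}(0)\) be the conditional probability that an independent simple
random walk from \(0\) avoids \(\mathcal K_R\) at all positive times.
Then~\cite[Proposition~4.3]{Gao26}
\begin{equation}\label{eq:escape}
 \E[\omega_0^Z\,e_{\mathcal K_R}(0)]\lesssim(\log R)^{-1/2}.
\end{equation}

\subsection{Steps and first connections}

For \(x,y\in\Z^d\), a path from \(\mu^{x,y}\) follows a nearest-neighbor sequence
\(x_0,\ldots,x_n\) of weight \((2d)^{-n}\). We call \(n\) its \emph{length}.
During its stay at \(x_i\), it collects a local time \(\tau_i\) and its returning
excursions cover a star with \(2d\) arms, one in each incident edge. By excursion
theory, these local times and recentered stars are i.i.d.\ given the sequence.
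The variable \(\tau_i\) is exponential with mean one. Given \(\tau_i\), an arm
covers a fraction at most \(a\) of its edge with probability
\(\exp(-\tau_i(a^{-1}-1)/(2d))\). Averaging over \(\tau_i\), this fraction has a
bounded density. The description is invariant under reversal. A \emph{walk} is
the same object with a free endpoint.

The \(i\)th \emph{step} consists of \(2d+1\) \emph{segments}: the edge
\([x_{i-1},x_i]\), followed by the arms at \(x_i\). A segment \(p\) starts in the
union of the earlier segments. Its other endpoint \(z_p\), which is \(x_i\) or the
tip of an arm, is its \emph{site}. An \emph{arc} is the union of a run of
consecutive steps, where the two extreme steps may be incomplete. We may list the
segments of an arc \(I\) using either orientation of the path. We write
\(I_{<p}\) for the union of those that precede \(p\).

A cluster that meets a step at \(x\) and is not inside one edge contains \(x\) or
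a neighbor of \(x\). Hence~\eqref{eq:two} gives
\begin{equation}\label{eq:steps}
 \P_D(\text{a given step at }x\lr\text{a given step at }x')\lesssim G(x,x').
\end{equation}

\begin{lemma}\label{lem:first}
Let \(I,J\) be arcs at distance greater than \(2\). The event \(\{I\lr J\}\) is the
disjoint union, over segments \(p\) of \(I\) and \(q\) of \(J\), of the events
\(\{p\lr q,\ I_{<p}\nlr J,\ p\nlr J_{<q}\}\). If \(p\) and \(q\) are more than two
steps from the ends of their arcs, this event equals
\begin{equation}\label{eq:first}
 \{z_p\lr z_q,\ I_{<p}\nlr J,\ z_p\nlr J_{<q}\}.
\end{equation}
The same holds, with no condition on the distance, when \(J\) is a single vertex.
\end{lemma}

\begin{proof}
Take the first \(p\) connected to \(J\), and then the first \(q\) connected to
\(p\). A cluster joining \(p\) to \(J\) contains a vertex and avoids the starting
point of \(p\), so it contains \(z_p\). The same reasoning applies to \(q\).
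\end{proof}

\subsection{The vertex function}

Take a walk \(I\) of length \(n\). For each segment \(p\) of its last step, run an
independent Brownian motion \(Z\) from \(z_p\), for infinite time. Define
\begin{equation}\label{eq:b}
 b(n)=\E\sum_p\omega_{z_p}^Z\one_{\{I_{<p}\nlr Z\}}.
\end{equation}
This function is nonincreasing. We omit integer parts throughout.

Let \(\ell'\) be the local time of \(Z\) at \(z_p\) before it reaches a vertex other
than \(z_p\). It is exponential, with mean one if \(z_p\) is a vertex, and with mean
of order \(a(1-a)\) if \(z_p\) is at fraction \(a\) of an edge. Since \(a\) has a
bounded density,
\begin{equation}\label{eq:envelope}
 \omega_{z_p}^Z\le\bar\omega:=(2\ell')^{-1/2},\qquad
 \E\,\bar\omega^{3/2}<\infty .
\end{equation}
If \(Z\) starts at \(0\), then \(\hL_0+\ell_0(Z)\) has the Gamma law of shape
\(\frac32\) and scale \(G(0,0)\). Therefore
\begin{equation}\label{eq:kappa}
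 \E\,\omega_0^Z=\kappa .
\end{equation}

\begin{lemma}\label{lem:b}
For \(n'\ge n\), we have \(b(n)-b(n')\lesssim((n'-n+1)/n)^{1/3}\). Stopping \(Z\)
after \(n'\) steps changes~\eqref{eq:b} by \(O((n/n')^{1/3})\). Moreover,
\[
 b(n)\lesssim(\log n)^{-1/12}\quad(d=6),\qquad
 b(n)-b(\infty)\lesssim n^{-1/6}\quad(d>6).
\]
\end{lemma}

\begin{proof}
By H\"older's inequality and~\eqref{eq:envelope}, an event of probability
\(\delta\) contributes \(O(\delta^{1/3})\) to~\eqref{eq:b}. By~\eqref{eq:steps}, the
\(s\)th step of \(I\) from its end is connected to the \(t\)th step of \(Z\) with
probability \(O((1+s+t)^{1-d/2})\). Summing over the relevant pairs \((s,t)\) proves
all claims except the bound for \(d=6\).

For that bound, take \(R=n^{1/3}\). Cauchy--Schwarz and~\eqref{eq:escape} give
\(\E e_{\mathcal K_R}(0)\lesssim(\log n)^{-1/4}\). A walk visits the box of radius
\(R\) after time \(n\) with probability \(O(n^{-2/3})\). Thus
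\(\P(I_{<p}\nlr Z)\lesssim(\log n)^{-1/4}\) when \(z_p=x_n\). If \(z_p\) is a tip in
the edge \([x_n,x']\), then \(Z\) must reach \(x'\) before \(x_n\). The reversed walk
can be seen as a walk from \(x'\) with a prescribed first jump, so the same bound
holds with an extra factor \(2d\).
\end{proof}

\section{The diagram expansion}\label{sec:expansion}

Until Section~\ref{sec:high}, we fix \(d=6\). Let \(r\) be large, let \(m\) be an
integer with \(|m-\log\log r|\le3\), and set
\[
 L_k=\exp(m^{k+2}),\qquad b_k=b(r^2L_k^{-4}),\qquad k\ge0 .
\]
``Independent of \(r\)'' always allows dependence on \(m\). A quantity is
\emph{negligible} if it is \(O((\log r)^{-A})\) for every \(A\), and \(\approx\)
denotes equality up to a negligible error. The basic examples are
\(L_k^CL_{k+1}^{-c}\) and \(L_k^Cr^{-c}\). The indices \(k\), the orders of the
expansions and the numbers of paths stay bounded as \(r\to\infty\), and constants
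may depend on them.

Fix \(\alpha\ge1\) and put \(\eps=e^{-\alpha m}\) and \(H=\eps^{-6}\). Choose a
smooth \(\chi:\mathbb R^d\to[0,1]\), supported in \(\{1\le|x|\le2\}\) and equal to
\(1\) on \(\{1+\eps\le|x|\le\frac32\}\), whose derivatives of order \(j\) are
\(O(\eps^{-j})\). Set
\[
 f(x)=Hr^{-4}\chi(x/r).
\]
Let \(\lambda\) satisfy \((\log r)^{-C}\le\lambda\le C\). Independently of the loop
soup, mark each vertex \(y\) at rate \(f(y)/(\kappa\lambda)\). For \(t\in[0,1]\), let
\(D_t\) be the complement of the closures of the clusters marked by time \(t\).
This is a Markov jump process. By~\eqref{eq:two},
\begin{equation}\label{eq:sparse}
 \P(\text{a given step is not contained in }D_t)\le L_0r^{-2}.
\end{equation}
Also \(\P_D(0\lr y)\ge\kappa^2G_D(0,y)\), and so
\begin{equation}\label{eq:rate}
 \theta_6(r)\ge\P(0\notin D_1)
 =\frac1{\kappa\lambda}\int_0^1\E\sum_yf(y)\P_{D_t}(0\lr y)\,dt
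 \ge\frac\kappa\lambda\int_0^1\E\,G_{D_t}f(0)\,dt .
\end{equation}

\subsection{Diagram measures}

A \emph{tree} rooted at \(x\) is either a path from \(\mu^{x,f}\), or a path from
\(\sum_y\mu^{x,y}\) with two trees rooted at its endpoint. A tree with one path is
a \emph{leg}. A \emph{diagram} \(\cD\) is a finite sequence of paths. We build
measures on diagrams from one of two initial measures: \(r^2\mu^{0,f}\), or the law
of two walks of prescribed lengths, the second starting at a prescribed step of
the first. The operations are as follows.
\begin{itemize}[itemsep=1pt]
\item \emph{Attach a tree} of a given shape at \(x_i\), and sum over the steps
\(i\) of an existing path.
\item \emph{Add a link}, that is, a path from \(\mu^{x_i,x'_j}\), and sum over the
steps \(i,j\) of two different existing paths.
\item Multiply by a bounded function of the \emph{times}, meaning the lengths and
attachment indices divided by \(r^2\). This function must be constant on the cells
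cut out by boundedly many hyperplanes.
\end{itemize}
The prescribed times and the multipliers are independent of \(r\). We also allow
finite sums of such measures.

The \emph{skeleton} of a diagram is the graph obtained by gluing abstract
intervals, one for each path and of the same length, according to the
attachments. Its \emph{nodes} are the endpoints of the paths and boundedly many
further points that we designate. A measure has \emph{rank} \(k\) if, on its
support, all lengths are at most \(r^2L_k^C\) and distinct nodes are at skeleton
distance at least \(r^2L_k^{-C}\). Two steps, or two arcs on different paths, are
\emph{distant} if their skeleton distance is at least \(r^2L_k^{-C}\).

\begin{lemma}[Truncation]\label{lem:crude}
Let \(\nu\) have rank \(k\).
\begin{enumerate}[label=\textup{(\roman*)},itemsep=1pt]
\item The mass of \(|\nu|\) is at most \(L_k^C\). For \(1\le\rho\le r\), the event
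that two specified distant steps are within spatial distance \(\rho\) has mass at
most \(L_k^C(\rho/r)^6\). In particular, outside a set of mass \(L_k^Cr^{-2}\), all
distant steps are at distance greater than \(4\).
\item Attach boundedly many trees in succession, or add one link between distant
arcs. The new measure has mass at most \(L_k^C\). Removing a part of mass at most
\(L_k^CL_{k+1}^{-c}\), by a restriction on the times, makes it of rank \(k+1\).
\end{enumerate}
\end{lemma}

\begin{proof}
Consider a skeleton with \(j\) independent cycles, in which every cycle has length
at least \(r^2L_k^{-C}\). Its edges shorter than \(r^2L_k^{-C-1}\) form a forest,
which we extend to a spanning tree. Use \(p_n\lesssim n^{-3}\) on the \(j\) other
edges, and sum over positions along the spanning tree. This gives
\begin{equation}\label{eq:span}
 \sum_{\text{positions}}\ \prod_{\text{edges}}p_n\le L_k^Cr^{-6j}.
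\end{equation}
Each link comes with three summed times. Each factor \(f\le L_0r^{-4}\) comes with
two, or with one and the initial factor \(r^2\). Hence the mass per unit volume of
times is at most \(L_k^C\). This proves the first claim. For the second, use
\(\one_{|x-y|\le\rho}\lesssim\rho^6(p_n+p_{n+1})(x,y)\) with \(n=C\rho^2\), which
adds one long cycle. There are at most \(r^4L_k^C\) pairs of steps, so (i) follows.

For (ii), write \(\langle x\rangle=1+|x|/r\). If
\(0\le\psi\le r^{-4}\langle\cdot\rangle^{-d-1}\) and \(M\ge1\), the Gaussian upper
bound gives
\[
 G\psi\lesssim r^{-2}\langle\cdot\rangle^{2-d},\qquad
 \sum_{n>Mr^2}p_n\psi\lesssim r^{-2}\bigl(\langle\cdot\rangle^{2-d}\wedge M^{1-d/2}\bigr)
 \le M^{-1/2}r^{-2}\langle\cdot\rangle^{3-d}.
\]
Since \(2d-5\ge d+1\), induction on the shape shows that
\begin{equation}\label{eq:tree}
 \text{a tree rooted at \(x\) has mass at most }H^Cr^{-2}\langle x\rangle^{2-d},
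\end{equation}
and that the part containing a path longer than \(Mr^2\) has mass at most
\(H^Cr^{-2}M^{-1/2}\). A tree attached to a tree is a larger tree. Links longer
than \(Mr^2\) have total mass at most \(L_k^CM^{-2}\). Neither operation creates a
short cycle, so the bound on the mass per unit volume still holds. Taking \(M=1\)
bounds the total mass. Now discard lengths above \(Mr^2\) with \(M=L_{k+1}^{c'}\)
and \(c'\) small. The remaining times at which a new node is within
\(r^2/L_{k+1}\) of another node have volume at most \((L_kM)^C/L_{k+1}\), and we
discard them too.
\end{proof}

After truncation, a link typically costs only a power of \(m\).

\begin{lemma}\label{lem:regular}
Let \(\nu\) have rank \(k\), and let \(\rho=rL_k^{-C}\). Outside a set of negligible
\(|\nu|\)-mass, every path \((x_i)\) and every other path \((x'_j)\) satisfy
\begin{equation}\label{eq:regular}
 \sup_y\sum_i(\rho+|x_i-y|)^{-2}\le m^C,\qquad
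 \sum_{i,j}(\rho+|x_i-x'_j|)^{-4}\le m^C .
\end{equation}
On a diagram satisfying~\eqref{eq:regular}, adding a link of length at least
\(\rho^2\) has mass at most \(m^C\), and attaching a leg has mass at most \(Hm^C\).
The mass of \(|\nu|\) is at most \(H^Cm^C\), and at most \(m^C\) if no factor \(f\)
occurs.
\end{lemma}

\begin{proof}
Split each path into two halves. For a link of length \(n\), the measure of the
increments of either half is at most \(Cn^{-3}\) times their free law. Thus the
increments of two halves of different paths have joint measure at most \(L_k^C\)
times the law of independent walks \(X,X'\). It suffices to
prove~\eqref{eq:regular} for \(X\) and all translates of \(X'\), with failure
probability \(L_k^C/L_{k+1}\).

We use Khasminskii's lemma: if a nonnegative additive functional has mean at most
\(a\) from every starting point, it exceeds \(Cja\) with probability at most
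\(e^{-j}\). For fixed \(y\), the first sum has mean at most
\(C\sum_{i\le r^2L_k^C}(\rho^2+i)^{-1}\le m^C\). Apply the lemma with
\(j=\log L_{k+1}\). Then take a union bound over a grid of spacing \(\rho\) in a box
of radius \(rL_k^{C'}\). For large \(C'\), the walks stay well inside this box with
sufficiently high probability, and points outside it contribute at most one.
This proves the first bound. Given \(X\), the mean of the second sum is at most
\(C\sup_y\sum_i(\rho+|X_i-y|)^{-2}\), by convolution with \(G\). The same argument
applied to \(X'\) proves the second bound.

The cost of a link follows from
\(\sum_{n\ge\rho^2}p_n(x,x')\lesssim(\rho+|x-x'|)^{-4}\), and that of a leg from
\(Gf(x)\lesssim H(r+|x|)^{-2}\). By~\eqref{eq:tree}, a tree costs \(H^Cm^C\).
Condition~\eqref{eq:regular} passes to subdiagrams, so integrating the paths in
reverse order proves the last claim.
\end{proof}

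\begin{lemma}[Scaling]\label{lem:scaling}
Let \(\nu\) have rank \(k\). For each path \(\gamma_i\), let \(v_i\ge0\) satisfy
\(v_i(x)=r^{-2}\mathsf v_i(x/r)+O(L_0r^{-3})\), where \(\mathsf v_i\ge0\) is
independent of \(r\), bounded by \(L_0\) and \(L_0\)-Lipschitz. Up to a negligible
error, \(\int e^{-\sum_iv_i(\gamma_i)}d\nu\) equals the corresponding integral for
Brownian motion in \(\mathbb R^6\) with generator \(\frac1{12}\Delta\). The latter is
independent of \(r\).
\end{lemma}

\begin{proof}
Cut each edge of the skeleton into \(M=L_{k+1}\) equal parts, and replace
\(v_i(\gamma_i)\) by its Riemann sum. By the domination of half paths in the last
proof, the error is at most \(L_k^CM^{-1/2}\). We now integrate a Lipschitz
function of \(O(M)\) positions against \(O(M)\) kernels \(p_n\), with
\(n=r^{2+o(1)}\). The local central limit theorem~\cite[Chapter~2]{LL10} replaces
each kernel by twice the Gaussian density on the correct parity class. The error
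is \(O(r^{-1})\) in \(\ell^1\) and \(O(r^{-1}n^{-3})\) in \(\ell^\infty\). As
in~\eqref{eq:span}, the total error is at most \(M^Cr^{-1}\). The factors of two
cancel against the parity restrictions, of which there is one for each summed
position and one for each link length. Finally, replacing the sums over
positions and times by integrals costs at most \(M^Cr^{-1}\).
\end{proof}

\subsection{Junctions}

Paths inserted by~\eqref{eq:insert} start at sites. We call an attachment \(v\) a
\emph{junction} if we sum over the segments \(p\) of the step concerned, start the
new path \(\gamma\) at \(z_p\), and include the factor
\[
 F_v=\omega_{z_p}^\gamma\one_{\{I_v\nlr J_v\}}.
\]
Here \(I_v\) is an arc of the old path ending just before \(p\), and \(J_v\) is an arc
of \(\gamma\) starting at \(z_p\). Both arcs run from \(v\) to another node. If \(z_p\)
is a tip in the edge \([x_i,x']\), then \(F_v=0\) unless \(\gamma\) reaches \(x'\)
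before \(x_i\). We count that initial piece as step \(0\) together with a jump from
\(x_i\) to \(x'\). Thus a junction is an ordinary attachment with some extra local
data, whose conditional mass is bounded. The final end of a link is treated in the
same way after reversal. By~\eqref{eq:envelope} and H\"older's inequality, the
exceptional sets of Lemma~\ref{lem:crude} remain negligible in the presence of
junctions.

The free end \(y\) of a leg \(\gamma\) may carry the factor \(F_y=\omega_y^\gamma\). We
call it a \emph{weighted end} and treat it like a junction with \(I_y=\varnothing\).

Fix \(t\in[0,1]\) and write \(D=D_t\). A \emph{weight} is a function
\[
 W=\one_{\cD\subset D}\,\varphi\bigl(v_1(\gamma_1),v_2(\gamma_2),\ldots\bigr),
\]
where \(\varphi\ge0\) is bounded and Lipschitz, and the potentials
\(0\le v_i\le L_0r^{-2}\) may depend on \(D\). Paths that are inserted later enter
\(W\) only through the indicator. A \emph{state} of rank \(k\) is an expression
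\begin{equation}\label{eq:state}
 \mathcal S=\E\int\nu(d\cD)\,W\,\E_D\Bigl[\Psi(\eta)\prod_vF_v\Bigr].
\end{equation}
Here \(\nu\) has rank \(k\), and the product runs over \(V\) junctions and
\(\iota\in\{0,1\}\) weighted ends. The function \(\Psi\) is bounded, and \(\eta\) is a
bounded list of indicators \(\one_{I\lr J}\) for pairs of distant arcs whose
endpoints are nodes. In an integral without factors \(F_v\), all attachments are
ordinary. All estimates below are uniform in \(t\) and in the potentials.

\begin{lemma}[Evaluation]\label{lem:eval}
In a state of rank \(k\), put \(M=L_{k+1}\), \(T=r^2M^{-4}\) and \(T_*=r^2M^{-3}\).
Let \(I_v^0\) consist of the \(T\) steps of \(I_v\) nearest to \(v\), and \(J_v^0\) of
the \(T_*\) steps of \(J_v\) nearest to \(v\). Define \(F_v^0\) using these arcs. Then
\[
 \E\int d\nu\,W\,\E_D\prod_vF_v^0\approx\kappa^\iota b_{k+1}^V\,\E\int W\,d\nu .
\]
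\end{lemma}

\begin{proof}
By Lemma~\ref{lem:crude}(i) at rank \(k+1\), we may compute the local time in
\(F_v^0\) from \(J_v^0\) alone. Write \(F=\prod_vF_v^0\) and
\(K=\bigcup_v(I_v^0\cup J_v^0)\). Each error below integrates to at most
\(L_k^CM^{-c}\).

\smallskip\noindent\textbf{Step 1: Removing the domain.}
Fix the diagram. The functional \(F\) is decreasing in the loop soup, so
\(\E_DF\ge\E F\) when \(K\subset D\). It is determined by the clusters meeting \(K\),
so the Markov property gives
\(\E[\one_{K\subset D}\E_DF]=\E[\one_{K\subset D}F]\le\E F\).
By~\eqref{eq:sparse},
\[
 \E\bigl[\one_{K\subset D}|\E_DF-\E F|\bigr]\le\P(K\not\subset D)\,\E F
 \lesssim L_0M^{-3}\prod_v\bar\omega_v .
\]

\smallskip\noindent\textbf{Step 2: Factorization.}
Let \(\rho=r/M\). By Lemma~\ref{lem:crude}(i) and Gaussian tail bounds, we may
assume that the points \(v\) are more than \(5\rho\) apart, and that
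\(I_v^0\cup J_v^0\) lies within \(\rho\) of \(v\). Some cluster meeting these arcs
leaves the box of radius \(2\rho\) around \(v\) with probability at most
\(CT_*\theta_6(\rho/2)\lesssim M^{-1}\log r\). Otherwise \(F_v^0\) is unchanged when
we keep only the loops in this box. The boxes are disjoint, so we may replace
\(\E F\) by \(\prod_v\E F_v^0\).

\smallskip\noindent\textbf{Step 3: Averaging.}
Let \(T'=r^2M^{-2}\). Delete from \(W\) all steps within skeleton distance \(T'\) of a
point \(v\). By~\eqref{eq:sparse} and the bound on the potentials, the mean change
is \(O(L_0M^{-2})\). At a weighted end, also evaluate \(f\) at the position \(T'\)
steps earlier. The rest of the integrand now depends on these steps only through
the positions \(\mathbf y\) at distance \(T'\) along the branches at \(v\).

Run these branches as free walks from the origin. Let \(\xi\) be \(\E F_v^0\),
integrated over the local data of the junction. It depends on the first \(T_*\)
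steps only and is bounded in \(L^{3/2}\). For \(x,x'\) of equal parity, we have
\(\sum_y|p_n(x,y)-p_n(x',y)|\lesssim|x-x'|n^{-1/2}\). Hence
\[
 \sum_{\mathbf y}\bigl|\E[\xi;\mathbf y]-\E[\xi]\,\P(\mathbf y)\bigr|
 \lesssim(T_*/T')^{1/2}=M^{-1/2}.
\]
Apply the argument for~\eqref{eq:span} with each of these neighborhoods contracted
to a point. It shows that we may replace \(\xi\) by its mean. By Lemma~\ref{lem:b}
and~\eqref{eq:kappa}, this mean is \(b_{k+1}+O(M^{-1/3})\) at a junction and
\(\kappa+O(M^{-1/3})\) at a weighted end. Restoring the deleted steps completes the
proof.
\end{proof}

\subsection{Expansion to arbitrary order}

Call a path \emph{required} if \(\Psi(\eta)=0\) whenever all the indicators
involving that path vanish.

\begin{proposition}\label{prop:expand}
For every state of rank \(k\) and every \(N\ge0\),
\begin{equation}\label{eq:expand}
 \mathcal S\approx\kappa^\iota\sum_{j<N}b_{k+2j+1}^{V+2j}\,\E\int W\,d\nu_j
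 +O\Bigl(b_{k+2N+1}^{V+2N}\,\E\int W\,d\bar\nu_N\Bigr).
\end{equation}
Here \(\nu_j\) has rank \(k+2j\) and arises from \(\nu\) by adding \(j\) links and
multiplying by a function of the times. The measure \(\bar\nu_N\ge0\) arises from
\(|\nu|\) in the same way, with \(N\) links. Moreover:
\begin{enumerate}[label=\textup{(\alph*)},itemsep=1pt]
\item \(\nu_0=\Psi(0)\nu\).
\item If more than \(2j\) paths are required, then \(\nu_j=0\).
\item Suppose that \(\Psi=1\) and that the rectangles \(I_v\times J_v\) of pairs of
steps are disjoint. Then \(-\nu_1\) is the truncation of the measure obtained by
adding a link over all pairs in
\(\bigcup_v(I_v\times J_v)\setminus(I_v^0\times J_v^0)\).
\end{enumerate}
\end{proposition}

\begin{proof}
For \(N=0\), use \(|\Psi|\le C\), \(F_v\le F_v^0\) and Lemma~\ref{lem:eval}. For the
induction step, replace each \(F_v\) by \(F_v^0\). Move into \(\Psi\) the conditions on
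the two remaining rectangles \((I_v\setminus I_v^0)\times J_v\) and
\(I_v^0\times(J_v\setminus J_v^0)\). With the new endpoints as nodes, these are
distant pairs at rank \(k+1\), and \(\Psi(0)\) is unchanged. Now write
\[
 \Psi(\eta)=\Psi(0)+\sum_i\eta_i
 \bigl[\Psi(\eta_1,\ldots,\eta_{i-1},1,0,\ldots,0)
      -\Psi(\eta_1,\ldots,\eta_{i-1},0,0,\ldots,0)\bigr].
\]
By Lemma~\ref{lem:eval}, the term \(\Psi(0)\) gives the term \(j=0\)
of~\eqref{eq:expand}.

In the \(i\)th term, decompose \(\eta_i=\one_{I\lr J}\) by Lemma~\ref{lem:first}. The
event that \(I\) and \(J\) are within distance \(2\) is negligible.
By~\eqref{eq:steps} and Lemma~\ref{lem:crude}(ii), we may discard the pairs
\((p,q)\) with a member within \(r^2/L_{k+2}\) steps of a node. For the other pairs,
apply~\eqref{eq:insert} at \(z_p,z_q\). This adds a link \(\gamma\), which we truncate
to rank \(k+2\). By~\eqref{eq:update}, the last two conditions in~\eqref{eq:first}
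become
\[
 I_{<p}\nlr J,\qquad I_{<p}\nlr\gamma,\qquad J_{<q}\nlr\gamma .
\]
The first concerns a distant pair. The other two, together with the weights
in~\eqref{eq:insert}, are two new junctions.

It remains to follow the old factors. The old weights \(\omega\) are unchanged
outside a negligible set, because \(\gamma\) is distant from the old junctions. Each
old indicator changes by~\eqref{eq:update}. In particular, \(F_v^0\) is multiplied
by \(1-\one_{I_v^0\lr\gamma}\one_{J_v^0\lr\gamma}\). For an old arc \(I'\), either \(p\)
or \(q\) is one of its segments and \(\one_{I'\lr\gamma}=1\), or \(I'\) is distant from
\(\gamma\). The order of the nodes along the paths decides which case occurs. After
splitting according to this order, the \(i\)th term is therefore a finite sum of
states of rank \(k+2\) with \(V+2\) junctions. Induction proves~\eqref{eq:expand}
and~(a).

A required path remains required unless it contains \(I\) or \(J\), and
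\(\Psi(0)=0\) as long as some path is required. This proves~(b). In case~(c), the
pair \((p,q)\) lies in no other rectangle. So no other condition is violated when
all new distant indicators vanish, and the new value of \(\Psi(0)\) is \(-1\).
\end{proof}

The next lemma brings the marked clusters into this framework.

\begin{lemma}\label{lem:hit}
Let \(\nu\) have rank \(k\), and let \(\gamma_1,\ldots,\gamma_q\) be different paths of
the diagram, with \(q\ge1\). Up to a negligible error,
\[
 \E\int d\nu\,W\sum_yf(y)\,\P_D(y\lr\gamma_i\text{ for all }i\le q)
\]
is a state of rank \(k+1\) with \(V=\iota=1\). It is obtained by attaching a leg
\(\gamma\) to \(\gamma_1\), and \(\Psi=\prod_{i=2}^q\one_{\gamma\lr\gamma_i}\). In
particular, \(q-1\) paths are required.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:first} with \(I=\gamma_1\) and \(J=\{y\}\). Discard the segments
near nodes, apply~\eqref{eq:insert}, and truncate by Lemma~\ref{lem:crude}(ii).
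\end{proof}

\section{The flow of the vertex function}\label{sec:flow}

\subsection{Comparison of scales}

\begin{lemma}\label{lem:lower}
We have \(b(n)\gtrsim(\log n)^{-6}\) for large \(n\).
\end{lemma}

\begin{proof}
Take \(\alpha=1\) and \(\lambda=1/\kappa\), so that \(H\asymp(\log r)^6\). Use a union
bound over the marks, Lemma~\ref{lem:hit} at \(t=0\), and
Proposition~\ref{prop:expand} with \(N=0\). We obtain
\[
 r^2\E\,G_{D_1}f(0)\ge r^2\int\mu^{0,f}(d\gamma)\Bigl(1-\sum_yf(y)\P(y\lr\gamma)\Bigr)
 \ge cH-Cb_2H^2-o(1).
\]
By~\eqref{eq:rate} and~\eqref{eq:known}, the left side is \(o(H)\). Hence
\(b(r)\ge b_2\gtrsim1/H\).
\end{proof}

From now on,
\[
 \lambda=b(r^2),\qquad g(n)=c_*b(n)^2,\qquad c_*=27/\pi^3 .
\]
The Brownian motion of Lemma~\ref{lem:scaling} has return density \(c_*s^{-3}\) at
time \(s\).

\begin{lemma}\label{lem:poly}
For every \(A\), each of the ratios \(b_k/\lambda\), \(k\ge1\), and
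\(b(er^2)/\lambda\) equals \(Q(\lambda^2)+O((\log r)^{-A})\) for a polynomial \(Q\) of
bounded degree with \(Q(0)=1\). Its coefficients are \(O(m^C)\) and are independent
of \(r\). In particular, \(b_k=\lambda(1+O(\lambda^2m^C))\).
\end{lemma}

\begin{proof}
Let \(n=r^2L_k^{-4}\), or let \(k=0\) and \(n\in\{r^2,er^2\}\). In~\eqref{eq:b}, stop
\(Z\) after \(r^2L_k\) steps, and prolong \(I\) by \(r^2\) unconstrained steps. By
Lemma~\ref{lem:b}, this represents \(b(n)\), up to a negligible error, as a state of
rank \(k\) with \(t=0\) and \(V=W=\Psi=1\). Put \(\delta=(\log r)^{-1/12}\).
Proposition~\ref{prop:expand} and Lemmas~\ref{lem:regular} and~\ref{lem:scaling}
give
\[
 b(n)=b_{k+1}+\sum_{j=1}^{N-1}c_j\,b_{k+2j+1}^{2j+1}+O(m^C\delta^{2N+1}),
\]
where the \(c_j=O(m^C)\) are independent of \(r\). Suppose that every \(b_k\) is an
odd polynomial in \(\lambda\), with coefficients of the required kind and linear
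term \(\lambda\), up to \(O(m^C\delta^{2i+1})\). This holds for \(i=0\). Substitute
these polynomials in the sum. Then \(b_1-\lambda\), \(b_{k+1}-b_k\) and
\(b(er^2)-b_1\) are odd polynomials without linear term, up to
\(O(m^C\delta^{2i+3})\). This proves the assertion for \(i+1\). Take \(i\) large and
divide by \(\lambda\), using Lemma~\ref{lem:lower}.
\end{proof}

\subsection{The two-loop term}

\begin{proposition}\label{prop:two}
Uniformly in \(a\in[0,1]\),
\[
 \frac1{g(e^an)}-\frac1{g(n)}=a\Bigl(1-\frac74g(n)\Bigr)
 +O\bigl(g(n)^2(\log\log n)^C\bigr).
\]
In particular, \(g(n)\sim1/\log n\).
\end{proposition}

\begin{proof}
Let \(n=r^2\) and \(g=g(n)\).

\smallskip\noindent\textbf{Step 1: The triangle.}
Let \(Y\) be the reversal of the walk in~\eqref{eq:b}, and stop \(Z\) after \(nL_1\)
steps. Then \(b(n)-b(e^an)\) is the weighted probability that \(Z\) is connected to a
step of \(Y\) with index in \((n,e^an]\), but not to the arc occurring in \(b(n)\).
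Apply Lemma~\ref{lem:first}, listing both paths away from their junction, and
insert a link \(\gamma\). Let \(s_1\) and \(s_2\) be its attachment indices on \(Y\) and
\(Z\), let \(s_3\) be its length, and put \(s=s_1+s_2+s_3\). These times have mass
\(p_s(0,0)\lesssim s^{-3}\). At negligible cost, we may therefore restrict
\(s_1-n\), \(s_2\) and \(s_3\) to \([n/L_0,nL_0]\). The conditions that remain are
\begin{equation}\label{eq:triangle}
 Y_{<p}\nlr Z,\qquad Y_{<p}\nlr\gamma,\qquad Z_{<q}\nlr\gamma,
\end{equation}
where \(Y_{<p}\) is the arc between the two junctions on \(Y\). This is a state of
rank \(1\) with three junctions and \(\Psi=1\). The relevant part of its skeleton is
a cycle with sides \(s_1,s_2,s_3\), together with a tail, namely the part of \(Z\)
after step \(s_2\).

In the Brownian diagram, the difference of two positions has the law of the
motion at time \(R\), where \(R\) is their effective resistance in the skeleton. A
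link between them thus has mean mass \(\int_0^\infty c_*(R+x)^{-3}dx=c_*/(2R^2)\).
Proposition~\ref{prop:expand}(c), with Lemmas~\ref{lem:regular},
\ref{lem:scaling} and~\ref{lem:poly}, gives
\begin{equation}\label{eq:twoterms}
 b(n)-b(e^an)=c_*\int\frac{ds_1ds_2ds_3}{s^3}
 \bigl(b_2^3-c_*b_4^5\,\mathcal J\bigr)+O(\lambda^7m^C).
\end{equation}
Here \(\mathcal J\) is the integral of \(1/(2R^2)\) over the three rectangles
in~\eqref{eq:triangle}. A corner of size \(T\times T_*\) is removed from each, where
\(T=nL_2^{-4}\) and \(T_*=nL_2^{-3}\).

\smallskip\noindent\textbf{Step 2: Computing \(\mathcal J\).}
Two points separated by \(x\) along the cycle have \(R=x(s-x)/s\). Set
\[
 \Phi(x)=\frac{2x-s}{2s}\log\frac x{s-x},\qquad\text{so that}\quad
 \Phi''(x)=\frac1{2R^2},\quad\Phi(s-x)=\Phi(x).
\]
The sides \(s_1\) and \(s_2\) contribute
\begin{align*}
 &\Phi(s_1+s_2)-\Phi(s_1)-\Phi(s_2)-\Phi(T+T_*)+\Phi(T)+\Phi(T_*)\\
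 &\qquad\approx\Phi(s_3)-\Phi(s_1)-\Phi(s_2)+\tfrac12\log(s/T),
\end{align*}
and the other two pairs of sides are analogous. The side \(s_1\) and the tail
contribute, up to a negligible error,
\[
 \int_{s_2}^{s_1+s_2}dx\int_0^\infty\frac{dy}{2(R+y)^2}
 =\frac12\log\frac{(s_1+s_2)(s_1+s_3)}{s_2s_3}.
\]
Hence
\[
 \mathcal J\approx\frac32\log\frac{s_1}T+\mathcal J_0,\qquad
 \mathcal J_0=\frac32\log\frac s{s_1}-\sum_{i=1}^3\Phi(s_i)
 +\frac12\log\frac{(s-s_2)(s-s_3)}{s_2s_3}.
\]
With this expression, we may extend the integral in~\eqref{eq:twoterms} to
\(s_1\in[n,e^an]\) and all \(s_2,s_3>0\), at negligible cost.

For fixed \(s_1\), the measure \(2s_1s^{-3}ds_2ds_3\) is a probability measure under
which \((s_1,s_2,s_3)/s\) is uniform on the simplex. Each coordinate \(\xi\) has
density \(2(1-\xi)\). Thus \(\E\log\xi=-\frac32\), \(\E\log(1-\xi)=-\frac12\) and, by
the symmetry of \(\Phi\),
\(\E\Phi(s_i)=\int_0^1(2\xi-1)\log\xi\,d\xi=\frac12\). Therefore
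\[
 \E\mathcal J_0=\frac94-\frac32+1=\frac74 .
\]

\smallskip\noindent\textbf{Step 3: Removing the cutoff.}
By~\eqref{eq:twoterms} and Lemma~\ref{lem:poly},
\(b(e^an)=b(n)(1-ag/2+O(g^2m^C))\). Apply this at the \(O(m^C)\) scales between
\(T\) and \(n\). It gives
\[
 b_2=\lambda\bigl(1+\tfrac12g\log(n/T)+O(g^2m^C)\bigr).
\]
On substitution in~\eqref{eq:twoterms}, the terms containing \(T\) cancel, and
\begin{align*}
 1-\frac{b(e^an)}{b(n)}
 &=\frac g2\int_n^{e^an}\frac{ds_1}{s_1}
   \Bigl(1-\frac32g\log\frac{s_1}n-\frac74g\Bigr)+O(g^3m^C)\\
 &=\frac{ag}2-\frac{3a^2+7a}8g^2+O(g^3m^C).
\end{align*}
Now use \((1-x)^{-2}=1+2x+3x^2+O(x^3)\). The terms in \(a^2\) cancel, which proves the
formula. Its right side is \(a+o(1)\) by Lemma~\ref{lem:b}, so
\(1/g(n)\sim\log n\).
\end{proof}

\subsection{All orders}

The polynomials obtained so far depend on \(m\). We remove this dependence by
interpolation. By Proposition~\ref{prop:two}, the values of \(e^m\lambda^2\) with
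\(\log\log r\in[m,m+1]\) become dense in a fixed interval. So, for a polynomial
\(Q(x)=\sum_kq_kx^k\) of bounded degree,
\begin{equation}\label{eq:interp}
 |Q(\lambda^2)|\le\delta\text{ for all these }r
 \quad\Longrightarrow\quad|q_k|\lesssim\delta e^{km}.
\end{equation}

\begin{lemma}\label{lem:glue}
Let \(X\) be a function of \(r\) alone. Suppose that for every \(N\ge1\) there are
polynomials \(Q_m\) of bounded degree such that
\(X(r)=Q_m(\lambda^2)+O((\log r)^{-N})\) whenever \(|m-\log\log r|\le2\). Then
\(X(r)\) has an asymptotic expansion \(\sum_{k\ge0}a_k\lambda^{2k}\), and
\(a_0=\lim_mQ_m(0)\).
\end{lemma}

\begin{proof}
By~\eqref{eq:interp}, the \(k\)th coefficient of \(Q_{m+1}-Q_m\) is
\(O(e^{(k-N)m})\). For \(k<N\), the \(k\)th coefficient of \(Q_m\) is therefore
\(a_k+O(e^{(k-N)m})\) for some \(a_k\). For \(k\ge N\), it is \(O(me^{(k-N)m})\). Hence
\(X(r)=\sum_{k<N}a_k\lambda^{2k}+O(m\lambda^{2N})\). This relation determines the
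\(a_k\), so they do not depend on \(N\).
\end{proof}

\begin{proposition}\label{prop:flow}
There are a constant \(B'\) and polynomials \(\widetilde P_k\), of degree \(k\) and
with leading coefficient \((7/4)^{k+1}/k\), such that for every \(N\),
\[
 y(t):=\frac1{g(e^t)}=t-\frac74\log t+B'
 +\sum_{k=1}^N\frac{\widetilde P_k(\log t)}{t^k}+o(t^{-N}).
\]
\end{proposition}

\begin{proof}
By Lemmas~\ref{lem:poly} and~\ref{lem:glue}, \(y(t+1)-y(t)\) has an asymptotic
expansion in powers of \(1/y(t)\). By Proposition~\ref{prop:two}, it begins with
\(1-\frac74y^{-1}\). The increment of \(y^{-k}\) begins with \(-ky^{-k-1}\). We can
therefore choose \(d_1,d_2,\ldots\) successively so that
\(\Theta(y)=y+\frac74\log y+\sum_{k\le N}d_ky^{-k}\) satisfies
\[
 \Theta(y(t+1))-\Theta(y(t))=1+O(t^{-N-2}).
\]
Summing, we see that \(\Theta(y(t))-t\) is within \(O(t^{-N-1})\) of a function of
period one. This function is a constant \(B'\), because
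\(\Theta(y(t+a))-\Theta(y(t))\to a\) for every \(a\in[0,1]\). Solve the resulting
equation for \(y\) by iteration. The terms \((\log t/t)^k\) are those of
\(-\frac74\log(1-\frac74t^{-1}\log t)\), which gives the leading coefficients.
\end{proof}

\section{The one-arm probability in dimension six}\label{sec:arm}

\subsection{Reduction to the marked clusters}

Recall that \(\lambda=b(r^2)\), and define
\[
 w(r)=r^2\int_0^1\E\,G_{D_t}f(0)\,dt .
\]

\begin{lemma}\label{lem:sandwich}
We have
\[
 \theta_6(r)\ge\frac{\kappa\,w(r)}{\lambda r^2},\qquad
 \theta_6((1+5\eps)r)\le(1+C\eps)\frac{\kappa\,w(r)}{\lambda r^2}+O(r^{-2-c}).
\]
\end{lemma}

\begin{proof}
The first inequality is~\eqref{eq:rate}. For the second, put
\(\Lambda_x=G(x,x)-G_D(x,x)\) with \(D=D_t\). The Markov property
and~\eqref{eq:sparse} give
\(\E\Lambda_x=\E[\phi_x^2;x\notin D]\lesssim r^{-1/2}\). For \(|y|\ge r\),
formula~\eqref{eq:two} implies
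\[
 \P_D(0\lr y)\le\kappa^2G_D(0,y)+CG(0,y)(\Lambda_0+\Lambda_y+r^{-1}).
\]
Thus the last inequality in~\eqref{eq:rate} is an equality up to \(O(r^{-2-c})\).

Let \(K\) be the set of vertices with \(|z|=\lceil(1+4\eps)r\rceil\), in any order.
It remains to bound \(\E\,\P_D(0\lr K)\) for \(D=D_1\). Put
\(F(x)=\E_D[|\phi_x|;x\lr K]\). If \(\Lambda_0\le\frac12\), the FKG inequality gives
\(\P_D(0\lr K)\lesssim F(0)\). The event \(\{\Lambda_0>\frac12\}\) contributes
\(O(r^{-1/2}\theta_6(r))\). We now use a subharmonicity property of \(F\), as
in~\cite[Lemma~3.5]{CD24} and~\cite[Lemma~2.7]{Gao26}. By~\eqref{eq:insert},
\[
 F(x)=\sum_{z\in K}\int\mu^{x,z}(d\gamma)\,\one_{\gamma\subset D}\,
 \E_D[\omega_z^\gamma;\gamma\nlr K_{<z}].
\]
The integrand increases when an initial part of \(\gamma\) is deleted from the inner
expectation. Stop Brownian motion \(Z\) at its first visit \(\zeta\) to a vertex with
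\(|x|\ge(1+3\eps)r\). The Markov property gives
\[
 F(0)\le\E_0\bigl[F(Z_\zeta);Z[0,\zeta]\subset D\bigr]
 \lesssim(\eps r)^{-2}\log r\;\P_0(Z[0,\zeta]\subset D),
\]
where we used~\eqref{eq:known} and the Gaussian tail of \(\phi_x\).

Take \(\psi:\Z^d\to[0,1]\) equal to \(0\) for \(|x|\le(1+2\eps)r\) and to \(1\) for
\(|x|\ge(1+3\eps)r\), with discrete Laplacian \(O((\eps r)^{-2})\). This Laplacian is
at most \(C\eps^{-2}H^{-1}r^2f\). Extend \(\psi\) linearly along the edges. Optional
stopping at \(\zeta\) or on leaving \(D\) gives
\(\P_0(Z[0,\zeta]\subset D)\lesssim\eps^{-2}H^{-1}r^2G_Df(0)\). Since
\(H=\eps^{-6}\) and \(D_t\) decreases, we obtain
\(\E F(0)\lesssim\eps^2(\log r)r^{-2}w(r)\lesssim\eps r^{-2}w(r)\).
\end{proof}

\subsection{The semilinear equation}

On vertices, \(G_D\) is the Green function of a killed random walk. By monotone
iteration and the maximum principle, for \(s\in[0,1]\) the equation
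\[
 u=G_D\bigl(sf-\tfrac12u^2\bigr)
\]
has a unique solution \(u=u_s^D\) with \(0\le u\le sG_Df\). It increases with \(s\) and
\(D\). Write
\(G_D^u\psi(x)=\int\mu^{x,\psi}(d\gamma)\one_{\gamma\subset D}e^{-u(\gamma)}\).
The resolvent identity gives
\begin{equation}\label{eq:u}
 u=G_D^u\bigl(sf+\tfrac12u^2\bigr),\qquad
 \partial_su=G_D^uf=G_Df-G_D^u(u\,G_Df).
\end{equation}
Let \(\mathsf u_s\ge0\) be the solution of
\(\frac1{2d}\Delta\mathsf u=\frac12\mathsf u^2-sH\chi\) on \(\mathbb R^d\) that
vanishes at infinity.

\begin{lemma}\label{lem:pde}
The function \(\mathsf u_s\) and its gradient are bounded by \(H^C\). In the full
space, \(u_s(x)=r^{-2}\mathsf u_s(x/r)+O(H^Cr^{-3})\). Moreover,
\(\mathsf u_1(0)=U_d(0)/d+O(\eps)\).
\end{lemma}

\begin{proof}
We have \(\mathsf u_s(x)\lesssim H(1+|x|)^{2-d}\). Differentiating its integral
equation repeatedly bounds the derivatives up to order three by
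\(H^C(1+|x|)^{2-d}\). So \(r^{-2}\mathsf u_s(\cdot/r)\) solves the lattice equation
with an extra source \(O(H^Cr^{-5}\langle x\rangle^{2-d})\). By the maximum
principle, its difference from \(u_s\) is at most the Green potential of this bound,
which is \(O(H^Cr^{-3})\).

Comparison in the unit cube gives \(\mathsf u_1(0)\le U_d(0)/d\). Conversely, let
\(0\le\psi\le1\) be supported in \(\{1+\eps\le|x|\le1+3\eps\}\) and equal to \(1\) on
\(\{|x|=1+2\eps\}\), with \(|\Delta\psi|\lesssim\eps^{-2}\). Since \(H\gg\eps^{-4}\),
the function \(\eps^{-2}\psi\) is a subsolution. Thus \(\mathsf u_1\ge\eps^{-2}\) on
\(\{|x|=1+2\eps\}\). For \(\rho=1+C\eps\) with \(C\) large, the solution
\(d^{-1}\rho^{-2}U_d(x/\rho)\) of the equation without source is at most
\(\eps^{-2}\) there. Hence \(\mathsf u_1(0)\ge\rho^{-2}U_d(0)/d\).
\end{proof}

\subsection{Expansion around the semilinear flow}

We now give each path \(\gamma_i\) of a diagram a \emph{level} \(\sigma_i\in[0,1]\),
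and write \(\sigma_*\) for the smallest level. For \(t\le\sigma_*\), set
\[
 W_t^D=\one_{\cD\subset D}\,e^{-S},\qquad S=\sum_iu^D_{\sigma_i-t}(\gamma_i).
\]
Diagram measures now include integration over the levels. Define
\[
 \langle\nu\rangle=\E\int W_{\sigma_*}^{D_{\sigma_*}}\,d\nu,\qquad
 \langle\nu\rangle_0=\int W_0^{D_0}\,d\nu .
\]
Let \(\nu^0\) be \(r^2\mu^{0,f}\), with a uniform level in \([0,1]\) and with the
length restricted to \([r^2/L_0,r^2L_0]\). By~\eqref{eq:u} and
Lemma~\ref{lem:pde},
\begin{equation}\label{eq:start}
 \langle\nu^0\rangle\approx w(r),\qquad
 \langle\nu^0\rangle_0\approx r^2u_1(0)\approx\mathsf u_1(0).
\end{equation}

For \(t\le\sigma\), a \emph{\((\sigma,t)\)-tree} rooted at \(x\) is one of the
following:
\begin{enumerate}[label=(\roman*),itemsep=1pt]
\item a path from \(\mu^{x,f}\), with its level integrated over \([t,\sigma]\);
\item a path from \((\sigma-t)\mu^{x,f}\), of level \(\sigma\);
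\item a path from \(\frac12\sum_y\mu^{x,y}\), of level \(\sigma\), with two
\((\sigma,t)\)-trees rooted at its endpoint.
\end{enumerate}
With the weight \(W_t^D\), type~(i) has mass exactly \(u_{\sigma-t}^D(x)\).
By~\eqref{eq:u} and induction, every shape has mass at most \(u_{\sigma-t}^D(x)\).

A \emph{round} is the following operation on a diagram measure. Integrate a new
variable \(t\) over \([0,\sigma_*]\). Attach boundedly many \((\sigma_i,t)\)-trees to
the existing paths \(\gamma_i\), possibly none. Then attach one leg and add boundedly
many links, all of level \(t\). Finally, multiply by a function of the times so that
the result has bounded rank. The smallest level of the new diagram is \(t\).

In the next lemma, it is essential that the power of \(H\) does not grow with the
number of rounds.

\begin{lemma}\label{lem:mass}
If \(\nu\) arises from \(\nu^0\) by boundedly many rounds, then
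\(\langle|\nu|\rangle\le H^2m^C\).
\end{lemma}

\begin{proof}
Fix \(t=\sigma_*\) and \(D=D_t\). Let \(\widehat S\) be \(S\) with each local time
\(\tau_i\) replaced by \(1\). Since \(u\le1\), the average of \(e^{-S}\) over the local
times is at most \(e^{-\widehat S/2}\). By Markov's inequality,
\begin{equation}\label{eq:Shat}
 \widehat S\le2S+m^C\quad\text{outside a set of negligible mass}.
\end{equation}
For \(C\) large, the region \(S>m^C\) has negligible weighted mass. We may thus assume
\(\widehat S\le m^C\) and~\eqref{eq:regular}. Both conditions pass to subdiagrams.

Integrate out the rounds in reverse order. By Lemma~\ref{lem:regular}, each link
costs \(m^C\), and the leg of the last round costs \(Hm^C\). Consider an earlier round,
with variable \(t'\ge t\). Its \((\sigma,t')\)-trees are dominated by
\((\sigma,t)\)-trees, which do not involve \(t'\). Let \(\sigma'\) be the smallest level
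of the paths that precede its leg. By~\eqref{eq:u}, integrating this leg together
with \(t'\) costs
\[
 \sum_x\int_t^{\sigma'}\partial_su^D_s(x)\big|_{s=t'-t}\,dt'
 =\sum_xu^D_{\sigma'-t}(x)\le\widehat S,
\]
where \(x\) runs over the steps of the preceding paths. In every round, each tree
also costs at most \(\widehat S\). The initial path has mass \(O(H)\).
\end{proof}

\begin{proposition}\label{prop:round}
Let \(\nu\) arise from \(\nu^0\) by boundedly many rounds. For every \(A\),
\[
 \langle\nu\rangle=\langle\nu\rangle_0+\sum_iQ_i(\lambda^2)\langle\nu^{(i)}\rangle
 +O((\log r)^{-A}).
\]
The sum is finite, and each \(\nu^{(i)}\) arises from \(\nu\) by one round. The
polynomials \(Q_i\) have bounded degree and vanish at zero. Their coefficients are
\(O(m^C)\) and are independent of \(r\).
\end{proposition}

\begin{proof}
Let \(D'\) be \(D\) with the closure of the cluster of \(y\) removed. Dynkin's formula
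for the jump process \(D_t\) gives
\begin{equation}\label{eq:dynkin}
 \langle\nu\rangle-\langle\nu\rangle_0=\E\int d\nu\int_0^{\sigma_*}dt\,
 \Bigl[\partial_tW_t^D+\frac1{\kappa\lambda}\sum_{y\in D}f(y)\,
 \E_D\bigl[W_t^{D'}-W_t^D\bigr]\Bigr]_{D=D_t}.
\end{equation}

\smallskip\noindent\textbf{Step 1: The effect of removing a cluster.}
Write \(h_\gamma=\one_{y\lr\gamma}\) and \(\delta_s=u_s^D-u_s^{D'}\ge0\). Almost
surely,
\[
 W_t^{D'}=W_t^D\,e^{\Sigma}\prod_i(1-h_{\gamma_i}),\qquad
 \Sigma=\sum_i\delta_{\sigma_i-t}(\gamma_i)\in[0,S].
\]
With \(u=u_s^D\), the equation for \(u_s^{D'}\) reads
\(u_s^{D'}=G_{D'}^u(sf+\frac12u^2-\frac12\delta_s^2)\). Subtracting it
from~\eqref{eq:u}, we obtain
\begin{equation}\label{eq:delta}
 \delta_s=\delta_s^{(1)}+\tfrac12G_{D'}^u(\delta_s^2),\qquad
 \delta_s^{(1)}(x)=\int\mu^{x,\,sf+u^2/2}(d\gamma)\,
 \one_{\gamma\subset D}\,e^{-u(\gamma)}h_\gamma .
\end{equation}
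The second identity in~\eqref{eq:u} and monotonicity in \(D\) also give
\begin{equation}\label{eq:deltabar}
 \delta_s(x)\le\int_0^sds'\int\mu^{x,f}(d\gamma)\,
 \one_{\gamma\subset D}\,e^{-u_{s'}^D(\gamma)}h_\gamma .
\end{equation}

Fix \(N\ge2\). Considering the cases \(\Sigma\le S/2\) and \(\Sigma>S/2\) separately,
we have
\[
 0\le e^{-S}\Bigl(e^\Sigma-\sum_{j<N}\frac{\Sigma^j}{j!}\Bigr)
 \le e^{\Sigma-S}(1\wedge\Sigma^N)\lesssim\frac{\Sigma^N}{(1+S)^N}.
\]
In the terms \(j<N\), substitute~\eqref{eq:delta} into itself. Stop when a term has
no factor \(\delta\) left, or has at least \(N\) factors \(\delta\) or \(\delta^{(1)}\).
The latter terms are remainders. In them, and in \(\Sigma^N\), bound \(\delta\)
by~\eqref{eq:deltabar}. Write each \(G_{D'}^u\) as a path integral with a factor
\(1-h_\gamma\), and each source \(u^2\) as two trees of type~(i).

This expresses \(W_t^{D'}-W_t^D\) as a finite sum of main terms and remainders. In a
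main term, some \((\sigma_i,t)\)-trees are attached to the diagram, and the integrand
is \(W_t^D\) times a nonempty product of indicators \(h\) on different paths. The terms
with exactly one indicator add up to
\begin{equation}\label{eq:linear}
 W_t^D\sum_i\bigl(\delta^{(1)}_{\sigma_i-t}(\gamma_i)-h_{\gamma_i}\bigr).
\end{equation}
Each remainder is bounded by a multiple of a similar expression with \(j\le N\) trees
and at least \(N\) indicators, in which the factor \(e^{-S}\) of the old paths is
replaced by \((1+S)^{-j}\).

\smallskip\noindent\textbf{Step 2: Reduction to states.}
Insert these terms in~\eqref{eq:dynkin}. By~\eqref{eq:steps}, the sum
\(\sum_yf(y)\E_Dh_\gamma\) is at most a constant times the mass of a leg attached to
\(\gamma\). Lemma~\ref{lem:crude}(ii) therefore allows us to truncate the trees.

Each tree comes with a factor \(\tau_i\) from the step where it is attached. We may
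replace this factor by its mean \(1\). Indeed, delete the star and the local time of
that step from the rest of the integrand. The error is \(O(r^{-c})\),
by~\eqref{eq:sparse}, \eqref{eq:steps} and \(u\le Gf\le L_0r^{-2}\), and what remains
is independent of \(\tau_i\). For fixed levels, every term now has the form treated
in Lemma~\ref{lem:hit}.

\smallskip\noindent\textbf{Step 3: The remainders.}
A remainder gives a state with at least \(N-1\) required paths. Apply
Proposition~\ref{prop:expand} to order \(\lceil(N-1)/2\rceil\). By~(b), only the
error term survives. By Lemma~\ref{lem:regular}, its links cost \(m^C\) and its leg
costs \(Hm^C\). By~\eqref{eq:Shat}, each tree costs \(\widehat S/(1+S)\le m^C\). The
mass of \(|\nu|\) is at most \(H^{C_0}m^C\), where \(C_0\) does not depend on \(N\). The
contribution to~\eqref{eq:dynkin} is thus \(O(\lambda^{N-1}H^{C_0+1}m^C)\). This is
\(O((\log r)^{-A})\) once \(N\) is large.

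\smallskip\noindent\textbf{Step 4: The main terms.}
Apply Proposition~\ref{prop:expand} to a high order \(N'\). By Lemma~\ref{lem:mass},
the error is \(O(\lambda^{2N'}H^2m^C)\). The term with \(j\) links is
\(\lambda^{-1}b_k^{2j+1}\langle\nu'\rangle\) for some \(k\), where \(\nu'\) arises from
\(\nu\) by one round. For \(j\ge1\), Lemma~\ref{lem:poly} puts this in the required
form.

For \(j=0\), only~\eqref{eq:linear} contributes. In it, each \(h_\gamma\) is replaced
by a leg attached to \(\gamma\). After undoing Step~2, this amounts to replacing
\(h_\gamma\) by \((G_Df)(\gamma)\). By~\eqref{eq:u}, the replacement turns
\(\delta_s^{(1)}\) into \(G_D^u(u\,G_Df)\). It therefore turns~\eqref{eq:linear} into
\[
 -W_t^D\sum_i\partial_su_s^D(\gamma_i)\big|_{s=\sigma_i-t}=-\partial_tW_t^D .
\]
Hence the terms \(j=0\) and the term \(\partial_tW_t^D\) in~\eqref{eq:dynkin} add up to
\((b_k/\lambda-1)\langle\nu'\rangle\), with negligible error. By
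Lemma~\ref{lem:poly}, this also has the required form.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix \(N\ge1\) and take \(\alpha=3(N+1)\). Starting from~\eqref{eq:start}, apply
Proposition~\ref{prop:round} \(R\) times. By Lemma~\ref{lem:mass}, the terms that
still contain a bracket \(\langle\cdot\rangle\) are \(O(\lambda^{2R}H^2m^C)\). This is
\(O((\log r)^{-N})\) for \(R\) large. By Lemmas~\ref{lem:scaling} and~\ref{lem:pde},
each \(\langle\nu\rangle_0\) is independent of \(r\) up to a negligible error. Thus
there is a polynomial \(Q_m\) of bounded degree, independent of \(r\), with
\[
 w(r)=Q_m(\lambda^2)+O((\log r)^{-N}),\qquad
 Q_m(0)=\mathsf u_1(0)\longrightarrow U_6(0)/6 .
\]

Put \(X(r)=\kappa^{-1}\lambda r^2\theta_6(r)\). Lemma~\ref{lem:sandwich},
Proposition~\ref{prop:two} and~\eqref{eq:known} give \(0\le w(r)\le X(r)\lesssim1\).
By~\eqref{eq:interp}, the \(k\)th coefficient of \(Q_m\) is \(O(e^{km})\). Let
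\(|m-\log\log r|\le2\) and \(r'=r/(1+5\eps)\). Lemma~\ref{lem:b} gives
\(b(r'^2)=\lambda(1+O((\log r)^{-N}))\), and so
\(w(r')=w(r)+O((\log r)^{-N})\). Apply Lemma~\ref{lem:sandwich} at \(r\) and at \(r'\)
to obtain
\[
 X(r)=Q_m(\lambda^2)+O((\log r)^{-N}).
\]
By Lemma~\ref{lem:glue}, \(X(r)\) has an asymptotic expansion in powers of
\(\lambda^2\), with constant term \(U_6(0)/6\).

Write \(y=y(2\log r)=1/(c_*\lambda^2)\). In the sense of asymptotic series,
\[
 r^4\theta_6(r)^2=\kappa^2c_*\,yX(r)^2
 \sim\frac{\kappa^2c_*U_6(0)^2}{18}\Bigl(\frac y2+c_0+\frac{c_1}y+\cdots\Bigr).
\]
The prefactor equals \(3U_6(0)^2/(\pi^4G(0,0))=A_6^2\). Substituting
Proposition~\ref{prop:flow} with \(t=2\log r\) completes the proof.
\end{proof}

\section{Dimensions above six}\label{sec:high}

\begin{proof}[Proof of Theorem~\ref{thm:high}]
Let \(d>6\). We need only ranks up to four. For a small \(\beta>0\), take
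\[
 L_k=r^{\beta^{5-k}}\quad(0\le k\le4),\qquad
 \eps=L_0^{-\beta},\qquad H=\eps^{-6},
\]
and let negligible mean \(O(r^{-c})\) for some \(c>0\). The exponents \(C,c\) in
Lemmas~\ref{lem:crude} and~\ref{lem:eval} do not depend on the choice of the
\(L_k\). For \(\beta\) small, the errors \(H^CL_0^{-c}\), \(L_k^CL_{k+1}^{-c}\) and
\(L_k^Cr^{-c}\) are therefore negligible. The proofs of Lemmas~\ref{lem:crude},
\ref{lem:eval}, \ref{lem:hit}, \ref{lem:sandwich} and~\ref{lem:pde} apply with
\(\theta_d\) in place of \(\theta_6\).

There is one simplification. The bound~\eqref{eq:span} now holds with \(r^{-dj}\),
so adding a link between distant arcs has mass at most \(L_k^Cr^{6-d}\).
By~\eqref{eq:steps}, all distant indicators vanish outside a negligible event.
Lemma~\ref{lem:eval} then gives, for a state of rank \(k\le3\),
\begin{equation}\label{eq:high}
 \mathcal S\approx\kappa^\iota b_{k+1}^V\,\Psi(0)\,\E\int W\,d\nu .
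\end{equation}

First repeat the proof of Lemma~\ref{lem:lower} with \(\eps\) replaced by a small
constant, using~\eqref{eq:high} and \(\theta_d(r)\lesssim r^{-2}\). It gives
\(cH-Cb_2H^2\le C\), and hence \(b(\infty)>0\).

Return to \(\eps=L_0^{-\beta}\) and set \(\lambda=b(\infty)\). Apply~\eqref{eq:dynkin}
to \(\nu^0\), and carry out Steps~1 and~2 of the proof of
Proposition~\ref{prop:round} with \(N=2\). Every term with at least two indicators,
including every remainder, has \(\Psi(0)=0\). It is negligible by~\eqref{eq:high}. As
in Step~4, the other terms add up to \((b_k/\lambda-1)\langle\nu'\rangle\). This is
negligible by Lemmas~\ref{lem:b} and~\ref{lem:crude}. Thus~\eqref{eq:start} and
Lemma~\ref{lem:pde} give
\[
 w(r)=U_d(0)/d+O(r^{-c}).
\]
The theorem follows from Lemma~\ref{lem:sandwich}.
\end{proof}

\end{document}
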